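\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cutoff and limit profiles for random reversals and block transpositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that shuffling $n$ markers by random reversals has a cutoff at time $\frac12 n\log n$, which closes the gap between Durrett's lower and upper bounds, and we compute the limiting distance to equilibrium throughout the cutoff window. The same is done for block transpositions, and for every symmetric ergodic shuffle that cuts a cycle at a fixed number of random places and reassembles the pieces into a cycle. These walks are not invariant under conjugation. In place of characters we use an inequality between consecutive symmetrizers, which bounds all the eigenvalues near $1$ with the sharp constant.
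\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper determines how many random reversals are needed to randomize a permutation. A \defi{reversal} chooses an interval of positions and writes the entries in it backwards. It is the basic model of a chromosomal inversion. Durrett \cite{durrett} proved that the mixing time of the resulting walk on $\Sg_n$ lies between $(\frac12-o(1))n\log n$ and $(2+o(1))n\log n$. To the best of our knowledge, neither the correct constant nor the existence of a cutoff has been established before; see \cite{CCM,morris} for reversals of bounded length, and \cite{BD} for the behavior of the walk at times of order $n$. Sharp results are available for walks with more symmetry:
\begin{itemize}
\item for random transpositions, the cutoff is due to Diaconis and Shahshahani \cite{DS}, and the limit profile to Teyssier \cite{teyssier} (see also \cite{JS});
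\item for $k$-cycles and other conjugacy classes, see \cite{BSZ,BS,NOT};
\item for the unconstrained rewiring of a perfect matching, see \cite{DH,OT}.
\end{itemize}
Reversals do not form a conjugacy class, so characters do not diagonalize the walk. A reversal does rewire two edges of a matching, but which of the two possible rewirings takes place depends on the whole configuration.

Our point of departure is the calculus of Young symmetrizers in \cite{raicu}, where the symmetrizer of a tableau is compared with that of a subtableau one box at a time. We make a comparison of this kind for one-row symmetrizers compressed to the span of the long cycles (Remark~\ref{rem:symmetrizers}), and obtain an inequality instead of a formula. No theorem of \cite{raicu} is used, and we prove nothing about the questions on defining ideals raised there.

The following terminology allows us to treat several shuffles at once. Fix $q\in\{1,2\}$ and take $n$ labeled \defi{beads}, each with two \defi{ends}, its head and its tail. A \defi{necklace} is a perfect matching of the $2n$ ends that joins the beads into a single cycle; when $q=1$ we require that heads be matched with tails. The $n$ matched pairs are the \defi{links} of the necklace. We write $\Omega_n$ for the set of necklaces, and $\pi$ for the uniform distribution on it. The \defi{relabeling group} $G_n$ permutes the beads, and when $q=2$ it may also interchange the two ends of any bead. It acts transitively on $\Omega_n$.

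A \defi{rule} is a symmetric, $G_r$-invariant stochastic matrix $Q$ on $\Omega_r$, for some $r\geq2$. It defines a Markov chain $P_n$ on $\Omega_n$ for every $n\geq r$: delete $r$ links chosen uniformly at random, regard the $r$ resulting paths as beads, and reconnect them according to $Q$. The rule is \defi{ergodic} if $P_s$ is irreducible and aperiodic for some $s\geq\max(r,3)$. Its \defi{rate} $\kappa>0$ is the expected number of links that are lost in one step; it depends neither on $n$ nor on the necklace.

\begin{theorem}\label{thm:main}
Fix an ergodic rule of rate $\kappa$ and a real number $c$, let $a=e^{-c}$, and let $t=t(n)$ be integers with
\begin{equation}\label{eq:time}
t=\frac n\kappa\,\bigl(\log n+c+o(1)\bigr).
\end{equation}
Start the chain at $x\in\Omega_n$, and write $F(y)=|x\cap y|$ for the number of links that $y$ shares with $x$. As $n\to\infty$,
\begin{equation}\label{eq:density}
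\sum_{y\in\Omega_n}\Bigl|P_n^t(x,y)-e^{-a}(1+qa)^{F(y)}\,\pi(y)\Bigr|\longrightarrow0.
\end{equation}
In particular,
\begin{equation}\label{eq:profile}
\dtv\bigl(P_n^t(x,\cdot),\pi\bigr)\longrightarrow\dtv\bigl(\Poi(1/q+e^{-c}),\Poi(1/q)\bigr).
\end{equation}
\end{theorem}

Here $\dtv$ is the total variation distance and $\Poi(\theta)$ is the Poisson law of mean $\theta$. The limit in (\ref{eq:profile}) tends to $1$ as $c\to-\infty$ and to $0$ as $c\to\infty$. The chain therefore has a cutoff at time $\frac1\kappa n\log n$, with a window of order $n$.

The main ingredient is an estimate for the top of the spectrum. Let $0=\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of $I-P_n$, listed with multiplicity, and let $k(i)$ be the least integer $k\geq0$ with $i\leq(qn^2)^k/k!$.

\begin{theorem}\label{thm:spectrum}
For every ergodic rule there are constants $\lambda_*,C>0$ such that the following holds for all large $n$. All eigenvalues of $P_n$ are at least $-1+\lambda_*$, and whenever $\lambda_i\leq\lambda_*$ we have
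\begin{equation}\label{eq:spectrum}
\lambda_i\geq\frac{\kappa\,k(i)}{n}\bigl(1-C\lambda_i^{1/3}\bigr).
\end{equation}
\end{theorem}

The proof uses the local-to-global method that goes back to Garland \cite{garland}, in the form developed by Kaufman and Oppenheim \cite{KO}, by Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}, and by Alev and Lau \cite{AL}. Applied directly to our chains, this method loses a constant factor. We avoid the loss by stopping the recursion while many links are still free, and comparing with the chain through Lemma~\ref{lem:marginal}. The resulting bound is accurate enough to determine the density in (\ref{eq:density}) without knowing any eigenvectors.

\begin{example}\label{ex:reversal}
Take $q=2$ and $r=2$. The set $\Omega_2$ has two elements, with no link in common, and we let $Q$ interchange them, so $\kappa=2$. Opening a necklace at bead $n$ identifies $\Omega_n$ with the signed permutations of $n-1$ markers, and a step of $P_n$ is a signed reversal, such as
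\[(1,\ \underline{2,\ 3,\ 4},\ 5)\longmapsto(1,\ \underline{-4,\ -3,\ -2},\ 5).\]
The cutoff is at $\frac12n\log n$, with profile $\dtv(\Poi(\frac12+e^{-c}),\Poi(\frac12))$.
\end{example}

\begin{remark}\label{rem:symmetrizers}
For $q=1$, necklaces are the $n$-cycles in $\Sg_n$. For a nonempty set $X$ of beads, let $\mathfrak a(X)=\sum_{\sigma\in\Sg_X}\sigma$, and let $\varpi$ be the coordinate projection of the group algebra onto the span of the $n$-cycles. Then $\varpi\,\mathfrak a(X)\,\varpi/(|X|-1)!$ cuts a necklace at $X$ and averages over all ways to reconnect it. Lemma~\ref{lem:onestep} compares averages of this kind when one more cut is made.
\end{remark}

By forgetting the signs in Example~\ref{ex:reversal} we obtain the result for Durrett's walk.

\begin{theorem}\label{thm:reversals}
Let $\mu_t$ be the law of the permutation in $\Sg_m$ obtained from the identity by reversing $t$ independent intervals of positions, each chosen uniformly among the intervals $[i,j]$ with $1\leq i\leq j\leq m$. If $t=\frac m2(\log m+c+o(1))$, then the total variation distance from $\mu_t$ to the uniform distribution converges to
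\[\dtv\bigl(\Poi(2+e^{-c}),\Poi(2)\bigr).\]
\end{theorem}

Section~\ref{sec:prelim} collects the elementary facts about necklaces that we need. Section~\ref{sec:examples} applies Theorem~\ref{thm:main} to specific shuffles and deduces Theorem~\ref{thm:reversals}. Theorem~\ref{thm:spectrum} is proved in Section~\ref{sec:spectrum}, and it is used in Section~\ref{sec:main} to prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We fix an ergodic rule, together with an integer $s$ as in the definition of ergodicity. Implied constants may depend on the rule. Inner products and norms of real functions on a finite set refer to the uniform probability measure, and $\|\cdot\|$ is the $L^2$ norm.

A \defi{face} is a set of at most $n-1$ links contained in some necklace, and $X_k$ is the set of faces with $k$ links. A face $\tau\in X_k$ joins the beads into $n-k$ paths. Regarding these paths as beads identifies the necklaces that contain $\tau$ with $\Omega_{n-k}$, uniquely up to $G_{n-k}$. Hence
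\begin{equation}\label{eq:counts}
|\Omega_n|=q^{n-1}(n-1)!,\qquad |X_k|=\binom nk\frac{|\Omega_n|}{|\Omega_{n-k}|}\leq\frac{(qn^2)^k}{k!},
\end{equation}
and $k$ random links of a uniform necklace form a uniform element of $X_k$. The set $X_1$ of possible links has $qn(n-1)$ elements, and each of them lies in a uniform necklace with probability
\[p_n=\frac1{q(n-1)}.\]

The matrix $P_n$ is symmetric and commutes with $G_n$. The stabilizer of a necklace in $G_n$ contains the rotations, which permute its links transitively. So each link of the current necklace is lost in the next step with probability exactly $\kappa/n$.

We write $\EE_n(f,g)=\ip{f}{(I-P_n)g}$ and $\EE_n(f)=\EE_n(f,f)$. For a function $f$ on $\Omega_n$ and $\tau\in X_{n-j}$, we let $f^\tau$ be the restriction of $f$ to the necklaces containing $\tau$, viewed as a function on $\Omega_j$. If $r\leq j\leq n$, one can choose $r$ random links by first choosing $j$ links and then $r$ of those. For $\tau$ uniform in $X_{n-j}$ this gives
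\begin{equation}\label{eq:local}
\|f\|^2=\E_\tau\|f^\tau\|^2,\qquad \EE_n(f)=\E_\tau\,\EE_j(f^\tau).
\end{equation}

A vector $(c_e)_{e\in X_1}$ is \defi{balanced} if $\sum_{e\ni u}c_e=0$ for every end $u$.

\begin{lemma}\label{lem:invariant}
Let $n\geq4$, and let $\Gamma$ be a $G_n$-invariant matrix indexed by $X_1$ whose entries have absolute value at most $\varepsilon$. For every balanced vector,
\[\Bigl|\sum_{e,e'}\Gamma(e,e')\,c_ec_{e'}\Bigr|\leq24\,\varepsilon\sum_ec_e^2.\]
\end{lemma}

\begin{proof}
The pairs $(e,e')$ with no bead in common form one orbit, on which $\Gamma$ has some value $A$. Suppose that $e,e'$ have exactly one bead in common, and that $u\in e$ and $u'\in e'$ are their ends on that bead, possibly equal. By invariance $\Gamma(e,e')$ depends only on $(u,u')$, and we write it as $A+B(u,u')$. For arbitrary $e,e'$ we then have
\[\Gamma(e,e')=A+\sum_{\substack{u\in e,\ u'\in e'\\ \text{on the same bead}}}B(u,u')+\Gamma'(e,e'),\]
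where $\Gamma'(e,e')=0$ unless $e$ and $e'$ join the same two beads. The first two terms contribute nothing on a balanced vector. The entries of $\Gamma'$ have absolute value at most $6\varepsilon$, and at most four of them in any row or column are nonzero.
\end{proof}

Let $F$ be as in Theorem~\ref{thm:main}. By (\ref{eq:counts}), for $k<n$ we have
\[\E_\pi\binom Fk=\frac{n}{(n-k)\,q^k\,k!}.\]
This tends to $q^{-k}/k!$, and $\E_\pi\binom Fk\leq(k+1)/k!$ for all $k$ and $n$. Thus $F$ converges in law to a variable $Z\sim\Poi(1/q)$, and all its exponential moments stay bounded. Consequently
\begin{equation}\label{eq:poisson}
\E_\pi\,\phi(F)\longrightarrow\E\,\phi(Z)\quad\text{for every $\phi$ of at most exponential growth.}
\end{equation}
The \defi{Charlier polynomials} $C_k$ are defined by $\sum_kC_k(u)z^k=(1+z)^ue^{-z/q}$. Since
\[\E\bigl[(1+z)^Ze^{-z/q}\cdot(1+w)^Ze^{-w/q}\bigr]=e^{zw/q},\]
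they satisfy
\begin{equation}\label{eq:charlier}
\E\,C_k(Z)C_l(Z)=\frac{\delta_{kl}}{q^kk!},\qquad e^{-a}(1+qa)^Z=\sum_{k\geq0}(qa)^kC_k(Z)\quad\text{in }L^2.
\end{equation}

\section{Reversals and block transpositions}\label{sec:examples}

Here we specialize Theorem~\ref{thm:main} to the standard models of genome rearrangement \cite{BP1,BP2}. We read a necklace from the head of bead $n$ to the tail of that bead. This identifies $\Omega_n$ with $\Sg_{n-1}$ when $q=1$, and with the group of signed permutations of $n-1$ markers when $q=2$. The links correspond to the $n$ gaps, including the two outer ones.

\begin{example}[Signed reversals]\label{ex:ergodic}
We check that the rule of Example~\ref{ex:reversal} is ergodic, with $s=4$. Reversals of lengths one and two generate the group of signed permutations, so $P_4$ is irreducible. If it were periodic, some linear character of the group would equal $-1$ on every reversal. The reversals of lengths one and two force it to be $-1$ on sign changes and on transpositions. The reversal of length three is the product of one transposition and three sign changes, so there the character is $+1$, a contradiction.
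\end{example}

\begin{example}[Block transpositions]\label{ex:blocks}
Take $q=1$ and $r=3$, and let $Q$ interchange the two elements of $\Omega_3$. A step chooses three gaps and exchanges the two adjacent blocks between them, so $\kappa=3$. For $s=4$ we get the walk on $\Sg_3$ generated by the adjacent transpositions and the $3$-cycles, which is irreducible and aperiodic. The cutoff is at $\frac13n\log n$, with profile $\dtv(\Poi(1+e^{-c}),\Poi(1))$.
\end{example}

\begin{example}[Mixtures]\label{ex:mixture}
On signed permutations, perform a random reversal with probability $\theta>0$, and a random block transposition otherwise. This is a rule with $q=2$, $r=3$ and $\kappa=3-\theta$, and it is ergodic by Example~\ref{ex:ergodic}. The cutoff is at $n\log n/(3-\theta)$, with the profile of Example~\ref{ex:reversal}.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:reversals}]
Apply Theorem~\ref{thm:main} to signed reversals, with $n=m+1$ and $x$ the identity. Let $\sigma\in\Sg_m$ be obtained from a uniform signed permutation by forgetting the signs, and let $\bar h$ be the density of $\mu_t$ with respect to the uniform distribution. Conditional expectation contracts $L^1$, so (\ref{eq:density}) gives
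\[\bigl\|\bar h-\E\bigl[e^{-a}(1+2a)^F\,\big|\,\sigma\bigr]\bigr\|_1\longrightarrow0.\]
Let $F'$ be the number of $i<m$ with $|\sigma(i+1)-\sigma(i)|=1$. It is classical that $F'$ converges in law to $Z'\sim\Poi(2)$ \cite{kaplansky}. With probability $1-O(1/m)$ no two such indices $i$ are consecutive, $\sigma(1)\neq1$, and $\sigma(m)\neq m$. Given such a $\sigma$, each of the $F'$ adjacencies is a link of $x$ for exactly one of the four choices of its two signs, these events are independent, and no other link of $x$ can occur. The conditional expectation above is then $e^{-a}(1+a/2)^{F'}$. The total variation distance equals $\E(1-\bar h)_+$, so it converges to
\[\E\bigl(1-e^{-a}(1+a/2)^{Z'}\bigr)_+=\dtv\bigl(\Poi(2+a),\Poi(2)\bigr).\qedhere\]
\end{proof}

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:reversals} also hold in continuous time. Indeed, (\ref{eq:density}) holds for every sequence satisfying (\ref{eq:time}), hence uniformly over times within $n^{2/3}$ of $t$. A Poisson variable of mean $t$ lies in that range with probability $1-o(1)$.
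\end{remark}

\section{Proof of Theorem \ref{thm:spectrum}}\label{sec:spectrum}

For $1\leq k\leq n-1$, define $D_k:L^2(X_k)\to L^2(X_{k-1})$ by letting $(D_kg)(\tau)$ be the average of $g$ over the faces that contain $\tau$. The adjoint $D_k^*$ averages over the $k$ ways of deleting a link. For a function $f$ on $\Omega_n$, define $f_k\in L^2(X_k)$ by $f_k(\tau)=\E f^\tau$. We have $D_kf_k=f_{k-1}$.

The next lemma is the recursion of \cite{KO,AL}, with the local eigenvalue estimated for necklaces. We include the proof.

\begin{lemma}\label{lem:onestep}
Let $1\leq k\leq n-3$ and $\ell=n-k+1$. For every $g\in L^2(X_k)$,
\begin{equation}\label{eq:onestep}
\|g\|^2-\|D_{k+1}^*g\|^2\geq\frac k{k+1}\cdot\frac{\ell(\ell-3)}{(\ell-1)(\ell-2)}\,\bigl(\|g\|^2-\|D_kg\|^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Consider first the possible links on $\ell$ beads. Two distinct links form a face unless they share an end, or use up all four ends of two beads. The adjacency matrix for the relation of forming a face is therefore
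\[J-M^{\mathsf T}M+I-T.\]
Here $J$ is the all-ones matrix, $M$ is the incidence matrix between ends and links, and $T$ is the permutation matrix sending a link to the link formed by the other two ends of its beads. The row sums equal $q(\ell-1)(\ell-2)$, and on functions of mean zero the matrix is bounded above by $2I$. So if $(e,e')$ is a uniform ordered pair of distinct links forming a face, then every function $\phi$ satisfies
\begin{equation}\label{eq:link}
\E\,\phi(e)\phi(e')\leq(\E\phi)^2+\gamma\Var\phi,\qquad\gamma=\frac2{(\ell-1)(\ell-2)}.
\end{equation}

Now take a uniform face in $X_{k+1}$, choose two distinct links $e,e'$ in it, and let $\tau\in X_{k-1}$ consist of the other links. Expanding the square gives
\[\|D_{k+1}^*g\|^2=\frac1{k+1}\|g\|^2+\frac k{k+1}\,\E\,g(\tau\cup\{e\})\,g(\tau\cup\{e'\}).\]
Conditionally on $\tau$ we may apply (\ref{eq:link}), so the last expectation is at most $\|D_kg\|^2+\gamma(\|g\|^2-\|D_kg\|^2)$. This gives (\ref{eq:onestep}), since the second fraction there equals $1-\gamma$.
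\end{proof}

List the singular values of $D_k$ in decreasing order, followed by infinitely many zeros, and write $\nu_i^{(k)}$ for one minus the square of the $i$-th term.

\begin{lemma}\label{lem:counting}
Let $3\leq j\leq n$ and $m=n-j+1$. If $1\leq k\leq m$ and $i>|X_{k-1}|$, then
\[\nu_i^{(m)}\geq\frac kn\Bigl(1-\frac2j\Bigr).\]
\end{lemma}

\begin{proof}
Let $k\leq b<m$ and $\ell=n-b+1$. For $i\leq|X_b|$, the $i$-th smallest eigenvalues of the operators $I-D_{b+1}D_{b+1}^*$ and $I-D_b^*D_b$ on $L^2(X_b)$ are $\nu_i^{(b+1)}$ and $\nu_i^{(b)}$. Lemma~\ref{lem:onestep} and the min-max principle give
\[\nu_i^{(b+1)}\geq\frac b{b+1}\cdot\frac{\ell(\ell-3)}{(\ell-1)(\ell-2)}\;\nu_i^{(b)}.\]
This also holds for $i>|X_b|$, because then $\nu_i^{(b+1)}=1$. By hypothesis $\nu_i^{(k)}=1$. The product over $b$ telescopes: when $k<m$ and $N=n-k+1$ we get
\[\nu_i^{(m)}\geq\frac km\prod_{\ell=j+1}^{N}\frac{\ell(\ell-3)}{(\ell-1)(\ell-2)}=\frac km\cdot\frac Nj\cdot\frac{j-2}{N-2}\geq\frac kn\cdot\frac{j-2}j.\qedhere\]
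\end{proof}

As a first consequence we find the order of the spectral gap.

\begin{lemma}\label{lem:poincare}
There is a constant $C_0$ such that $\Var f\leq C_0\,n\,\EE_n(f)$ for all $n\geq s$ and all functions $f$ on $\Omega_n$.
\end{lemma}

\begin{proof}
Assume that $\E f=0$, and let $m=n-s+1$. Since $P_s$ is irreducible, there is a constant $A$ with $\Var\leq A\,\EE_s$ on $\Omega_s$. By (\ref{eq:local}),
\[\|f\|^2-\|f_{m-1}\|^2=\E_\tau\Var f^\tau\leq A\,\EE_n(f).\]
The function $f_m$ is orthogonal to the constants, and Lemma~\ref{lem:counting} gives $\nu_2^{(m)}\geq1/(3n)$. Hence
\[\|f_{m-1}\|^2\leq\|f_m\|^2\leq3n\bigl(\|f_m\|^2-\|f_{m-1}\|^2\bigr)\leq3nA\,\EE_n(f).\]
Adding the two inequalities proves the lemma.
\end{proof}

The sharp constant comes from the following estimate for the marginals on single links.

\begin{lemma}\label{lem:marginal}
For $j\geq\max(s,4)$ and every function $f$ on $\Omega_j$,
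\[\kappa\,\Var f_1\leq\bigl(1+O(j^{-1/2})\bigr)\,\EE_j(f).\]
\end{lemma}

\begin{proof}
Assume that $\E f=0$. Put $V=\Var f_1$ and $c_e=f_1(e)$, and define $g(y)=\sum_{e\in y}c_e$. Every end lies in exactly one link of a necklace, so $p_j\sum_{e\ni u}c_e=\E f=0$ and the vector $(c_e)$ is balanced. Since $p_j|X_1|=j$, we have
\begin{equation}\label{eq:fg}
\ip fg=p_j\sum_ec_e^2=jV,\qquad \sum_ec_e^2=O(j^2V).
\end{equation}
For a uniform necklace $y$, the matrix $\Prob(e,e'\in y)-p_j\delta_{ee'}$ is invariant and has entries $O(j^{-2})$. Lemma~\ref{lem:invariant} yields
\begin{equation}\label{eq:gnorm}
\|g\|^2=jV+O(V).
\end{equation}

Let $\theta_e(y)$ be the probability that a step from $y$ creates the link $e$, with $\theta_e(y)=0$ if $e\in y$. Each link of $y$ is lost with probability $\kappa/j$, so
\begin{equation}\label{eq:generator}
(I-P_j)\,g=\frac\kappa j\,g-w,\qquad w=\sum_ec_e\theta_e.
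\end{equation}
To create $e$, a step must choose both of the links of $y$ that contain the ends of $e$. Thus $\theta_e(y)=O(j^{-2})$. The matrix $\ip{\theta_e}{\theta_{e'}}$ is invariant and has entries $O(j^{-4})$, so a second application of Lemma~\ref{lem:invariant} gives
\begin{equation}\label{eq:wnorm}
\|w\|^2=O(V/j^2).
\end{equation}
From (\ref{eq:gnorm}), (\ref{eq:generator}) and (\ref{eq:wnorm}) we get $\EE_j(g)=\kappa V\bigl(1+O(j^{-1/2})\bigr)$. Pairing (\ref{eq:generator}) with $f$, and using (\ref{eq:fg}), the Cauchy--Schwarz inequality and Lemma~\ref{lem:poincare}, we obtain
\[\kappa V=\EE_j(f,g)+\ip fw\leq\sqrt{\EE_j(f)}\Bigl(\sqrt{\EE_j(g)}+\sqrt{C_0j}\,\|w\|\Bigr)\leq\sqrt{\kappa V\,\EE_j(f)}\,\bigl(1+O(j^{-1/2})\bigr),\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
By (\ref{eq:local}) with $j=s$, the least eigenvalue of $P_n$ is at least that of $P_s$, which exceeds $-1$. This proves the first assertion when $\lambda_*$ is small.

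Inequality (\ref{eq:spectrum}) is trivial for $i=1$. Let $i\geq2$ and $\lambda=\lambda_i\leq\lambda_*$. By Lemma~\ref{lem:poincare} we have $\lambda\geq1/(C_0n)$. Set
\[j=\lceil\lambda^{-2/3}\rceil,\qquad m=n-j+1.\]
If $\lambda_*$ is small and $n$ is large, then $\max(s,4)\leq j\leq n/2$. Let $W$ be the span of eigenvectors for $\lambda_1,\ldots,\lambda_i$, so that $\EE_n(f)\leq\lambda\|f\|^2$ for $f\in W$. With $\tau$ uniform in $X_{m-1}$, Lemma~\ref{lem:poincare} and (\ref{eq:local}) give, for $f\in W$,
\[\|f\|^2-\|f_m\|^2\leq\|f\|^2-\|f_{m-1}\|^2=\E_\tau\Var f^\tau\leq C_0\,j\,\EE_n(f)\leq2C_0\lambda^{1/3}\|f\|^2.\]
In particular $f\mapsto f_m$ is injective on $W$ when $\lambda_*$ is small. Lemma~\ref{lem:marginal} and (\ref{eq:local}) give
\[\|f_m\|^2-\|D_mf_m\|^2=\E_\tau\Var (f^\tau)_1\leq\frac\lambda\kappa\bigl(1+O(\lambda^{1/3})\bigr)\|f\|^2.\]
By the min-max principle, $\nu_i^{(m)}\leq(\lambda/\kappa)\bigl(1+O(\lambda^{1/3})\bigr)$.

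Let $k=\min(k(i),m)$. By (\ref{eq:counts}) and the definition of $k(i)$ we have $i>|X_{k-1}|$, so Lemma~\ref{lem:counting} applies. Comparing the two bounds for $\nu_i^{(m)}$ gives
\[\frac{\kappa k}n\leq\lambda\bigl(1+C\lambda^{1/3}\bigr)\]
for a constant $C$. When $\lambda_*$ is small the right side is less than $\kappa/2$. Then $k<n/2<m$, so $k=k(i)$, and (\ref{eq:spectrum}) follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We write $P=P_n$ and $\beta_i=1-\lambda_i$. We decrease $\lambda_*$, if necessary, so that $\lambda_*<1$ and $C\lambda_*^{1/3}\leq1/8$. Let $\Pi$ be the orthogonal projection onto the span of the eigenvectors with $\lambda_i\leq\lambda_*$. By Theorem~\ref{thm:spectrum}, the operator $(I-\Pi)P$ has norm at most $1-\lambda_*$. Let
\[h_t^x(y)=\frac{P^t(x,y)}{\pi(y)},\]
so that $h_t^x=P^th_0^x$. Throughout this section $t$ satisfies (\ref{eq:time}). We first bound the norm of $\Pi h_t^x$, then show that the rest of $h_t^x$ is negligible, and finally identify $\Pi h_t^x$.

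\begin{lemma}\label{lem:norm}
The norm $\|\Pi h_t^x\|$ does not depend on $x$, and $\limsup_n\|\Pi h_t^x\|^2\leq e^{qa^2}$.
\end{lemma}

\begin{proof}
The first assertion holds because $G_n$ is transitive and commutes with $P$. Expanding in an orthonormal eigenbasis and averaging over $x$, we get
\[\|\Pi h_t^x\|^2=\sum_{\lambda_i\leq\lambda_*}\beta_i^{2t}.\]
Put $\varepsilon_k=\min\bigl(C(\kappa k/n)^{1/3},1/8\bigr)$. If $\lambda_i\leq\lambda_*$ and $k(i)=k$, then $\lambda_i\geq(1-\varepsilon_k)\kappa k/n$. This is clear when $\lambda_i\geq\kappa k/n$, and otherwise it follows from (\ref{eq:spectrum}). There are at most $(qn^2)^k/k!$ such indices $i$. Writing $t=\frac n\kappa(\log n+c_n)$, we see that their contribution to the sum is at most
\[\frac1{k!}\Bigl(q\,n^{2\varepsilon_k}\,e^{-2(1-\varepsilon_k)c_n}\Bigr)^k.\]
For $k\leq\sqrt n$ we have $\varepsilon_k=O(n^{-1/6})$, so the expression in parentheses is $qa^2+o(1)$, uniformly in $k$. For $k>\sqrt n$ it is $O(n^{1/4})$, and since $k!\geq(k/e)^k$ the contribution is at most $2^{-k}$ when $n$ is large. Summing over $k$ proves the lemma.
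\end{proof}

For the remaining eigenvalues we need to know that the chain spreads out after a linear number of steps. The proof uses the breakpoint graph of \cite{BP1}.

\begin{lemma}\label{lem:spread}
For every $0<\delta<1$ there is a positive integer $B$ such that, for large $n$,
\[h_{Bn}^x=u+v,\qquad u,v\geq0,\qquad\|u\|\leq n^{\delta n},\qquad\|v\|_1=o(1).\]
\end{lemma}

\begin{proof}
For a necklace $y$, the union of the matchings $x$ and $y$ decomposes into alternating cycles. The \defi{size} of a cycle is its number of $x$-links; a common link of $x$ and $y$ counts as a cycle of size one. Let $z(y)$ be the number of cycles.

\emph{Step 1: a pointwise bound.} Let $R$ be the chain on all perfect matchings of the $2n$ ends that chooses $r$ random links and rematches their ends uniformly. We have $P\leq(2r)!\,R$ entrywise on $\Omega_n$. The chain $R$ commutes with $\Sg_{2n}$, so $R^b(x,\cdot)$ is constant on the orbits of the stabilizer of $x$, a group of order $2^nn!$. If there are $m_i$ cycles of size $i$, the joint stabilizer of $x$ and $y$ has order
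\[\prod_i(2i)^{m_i}m_i!\leq2^n\,z(y)!.\]
So $R^b(x,y)\leq z(y)!/n!$ for every $b$, and therefore
\begin{equation}\label{eq:pointwise}
h_b^x(y)\leq2^n\,((2r)!)^b\,z(y)!.
\end{equation}

\emph{Step 2: the number of cycles.} Let $L=\lceil2/\delta\rceil$. Call a cycle small if its size is at most $L$, and let $S_b$ be the number of small cycles at time $b$. Call a step crowded if two of the chosen links lie on the same cycle and are separated along it by at most $L$ links of $x$. Whatever the current state is, a step is crowded with probability $O(L/n)$. Any step increases $S_b$ by at most $r$.

Consider a step that is not crowded. Deleting the chosen links turns each affected small cycle into a single path, and turns the other affected cycles into paths that each have more than $L$ links of $x$. The new cycles are unions of these paths. Hence $S_b$ does not increase, and it decreases if a link on a small cycle is lost. The expected number of such lost links is at least $\kappa S_b/n$, and their number never exceeds $r$. It follows that for large $n$, as long as $S_b\geq\delta n/4$, each step decreases $S_b$ with conditional probability at least $\eta=\kappa\delta/(8r)$.

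Take $B=\lceil3/\eta\rceil$. The expected number of crowded steps up to time $Bn$ is bounded, so with probability $1-o(1)$ the total of all increases of $S_b$ is at most $\delta n/4$. Since $S_0=n$, there are then fewer than $2n$ decreases. On the other hand, a binomial variable with parameters $Bn$ and $\eta$ is at least $2n$ with probability $1-o(1)$. Hence, with probability $1-o(1)$, the sequence $S_b$ falls below $\delta n/4$ by time $Bn$, and $S_{Bn}\leq\delta n/2$. At most $n/L\leq\delta n/2$ cycles are not small. So $z\leq\delta n$ at time $Bn$ with probability $1-o(1)$.

Let $u$ be the restriction of $h_{Bn}^x$ to $\{z\leq\delta n\}$, and let $v=h^x_{Bn}-u$. We have just shown that $\|v\|_1=o(1)$. By (\ref{eq:pointwise}), $\|u\|_\infty\leq e^{O(n)}n^{\delta n}\leq n^{2\delta n}$ for large $n$. Finally, $\|u\|^2\leq\|u\|_\infty\|u\|_1\leq n^{2\delta n}$.
\end{proof}

\begin{lemma}\label{lem:high}
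We have $\|(I-\Pi)h_t^x\|_1\to0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:spread} with $\delta<\min(1,\lambda_*/\kappa)$, and let $t'=t-Bn$. Then
\[(I-\Pi)h_t^x=(I-\Pi)P^{t'}u+P^{t'}v-\Pi P^{t'}v.\]
The first term has $L^2$ norm at most $e^{-\lambda_*t'}n^{\delta n}=o(1)$. The second has $L^1$ norm $\|v\|_1=o(1)$. The third equals $\sum_y\pi(y)v(y)\,\Pi h_{t'}^y$. The time $t'$ satisfies (\ref{eq:time}) with $c-\kappa B$ in place of $c$, so by Lemma~\ref{lem:norm} this sum has $L^2$ norm $O(\|v\|_1)=o(1)$.
\end{proof}

The last lemma gives lower bounds that match the upper bound of Lemma~\ref{lem:norm}.

\begin{lemma}\label{lem:lower}
For each fixed $k\geq0$ there are polynomials $C_{k,n}$ of degree $k$, converging coefficientwise to $C_k$, such that
\[\liminf_n\,\ip{\Pi h_t^x}{C_{k,n}(F)}\geq\frac{a^k}{k!}.\]
\end{lemma}

\begin{proof}
Write $p=p_n$, and consider the kernel
\[K(x,y)=\sum_{\substack{A\subset X_1\\|A|=k}}\ \prod_{e\in A}(\one_{e\in x}-p)(\one_{e\in y}-p).\]
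It is positive semidefinite and $G_n$-invariant. There are $F=|x\cap y|$ links in both $x$ and $y$, there are $2(n-F)$ in exactly one of them, and $|X_1|-2n+F$ in neither. So $K(x,y)$ is the coefficient of $z^k$ in
\[\left(\frac{(1+z(1-p)^2)(1+zp^2)}{(1-zp(1-p))^2}\right)^{F}\cdot(1-zp(1-p))^{2n}\,(1+zp^2)^{|X_1|-2n}.\]
The fraction has the form $1+z+O(z^2)$ and converges coefficientwise to $1+z$. The product of the last two factors converges coefficientwise to $e^{-2z/q}e^{z/q}=e^{-z/q}$. Hence $K(x,y)=C_{k,n}(F)$ for polynomials $C_{k,n}\to C_k$ of degree $k$ with leading coefficient $1/k!$.

Let $\varphi_i$ be an orthonormal eigenbasis of $P$, and put
\[w_i=\sum_{y,y'}\pi(y)\pi(y')K(y,y')\varphi_i(y)\varphi_i(y')\geq0.\]
For any function $\psi$ on the spectrum of $P$ we have
\begin{equation}\label{eq:trace}
\ip{\psi(P)h_0^x}{K(x,\cdot)}=\sum_i\psi(\beta_i)\,w_i,
\end{equation}
because the left side does not depend on $x$, and its average over $x$ is the right side. Let $\xi\leq r$ be the number of links lost in one step, so $\E\xi=\kappa$. Taking $\psi(\beta)=1$ and $\psi(\beta)=\beta$ in (\ref{eq:trace}) gives
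\begin{equation}\label{eq:moments}
\begin{gathered}
w:=\sum_iw_i=C_{k,n}(n)=\frac{n^k}{k!}\bigl(1+O(1/n)\bigr),\\
\frac1w\sum_i\beta_iw_i=\frac{\E\,C_{k,n}(n-\xi)}{C_{k,n}(n)}=1-\frac{\kappa k}n+O(n^{-2}).
\end{gathered}
\end{equation}
The function $\beta\mapsto\max(\beta,0)^t$ is convex, and it is at most $(1-\lambda_*)^t$ at the eigenvalues discarded by $\Pi$. By (\ref{eq:trace}) and Jensen's inequality,
\[\ip{\Pi h_t^x}{C_{k,n}(F)}=\sum_{\lambda_i\leq\lambda_*}\beta_i^tw_i\geq w\Bigl(1-\frac{\kappa k}n+O(n^{-2})\Bigr)^t-w(1-\lambda_*)^t.\]
The right side converges to $a^k/k!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H=e^{-a}(1+qa)^F$. For a fixed integer $N$, put
\[H_N=\sum_{k\leq N}(qa)^kC_{k,n}(F),\qquad \Sigma_N=\sum_{k\leq N}\frac{(qa^2)^k}{k!}.\]
By (\ref{eq:poisson}) and (\ref{eq:charlier}), as $n\to\infty$ we have $\|H_N\|^2\to\Sigma_N$ and $\|H-H_N\|^2\to e^{qa^2}-\Sigma_N$. The coefficients $(qa)^k$ are positive, so Lemma~\ref{lem:lower} gives $\liminf_n\ip{\Pi h_t^x}{H_N}\geq\Sigma_N$. Together with Lemma~\ref{lem:norm}, this shows that
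\[\limsup_n\|\Pi h_t^x-H_N\|^2\leq e^{qa^2}-2\Sigma_N+\Sigma_N=e^{qa^2}-\Sigma_N.\]
Since $\Sigma_N\to e^{qa^2}$ as $N\to\infty$, we conclude that $\|\Pi h_t^x-H\|\to0$. Lemma~\ref{lem:high} now gives $\|h_t^x-H\|_1\to0$, which is (\ref{eq:density}).

The total variation distance is $\frac12\|h_t^x-1\|_1$. By (\ref{eq:poisson}) it converges to $\frac12\E\,|e^{-a}(1+qa)^Z-1|$. The function $e^{-a}(1+qa)^Z$ is the density of $\Poi(1/q+a)$ with respect to $\Poi(1/q)$, so this proves (\ref{eq:profile}).
\end{proof}

\begin{remark}\label{rem:gap}
For $k=1$ the kernel $K$ annihilates the constants, so (\ref{eq:moments}) gives $\lambda_2\leq\kappa/n+O(n^{-2})$. Combined with Theorem~\ref{thm:spectrum}, this shows that the spectral gap of $P_n$ is $\frac\kappa n\bigl(1+O(n^{-1/3})\bigr)$.
\end{remark}

\end{document}
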